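\documentclass[a4paper,12pt,leqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{theorem}[subsection]{Theorem}
\numberwithin{equation}{subsection}
\setlist[enumerate,1]{(a)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ql}{\Q_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gr}{\mathrm{gr}}
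\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\pH}{\prescript{p}{}{\cH}}
\newcommand{\simto}{\xrightarrow{\sim}}

\begin{document}
\title{The weight-monodromy conjecture for rigid surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the second $\ell$-adic cohomology group of any smooth proper
rigid surface over a $p$-adic local field is monodromy-pure, and that the
Weil--Deligne representations of such a surface do not depend on
$\ell\neq p$. No semistable model is assumed. This settles the
two-dimensional case of a conjecture of Hansen and Zavyalov and, for
$\ell\neq p$, of a conjecture of Scholze and a question of Petrov and
Zavyalov. The main step works in every dimension: the two highest weight
pieces of the middle cohomology carry rational structures that are polarized
by monodromy.
\end{abstract}

\section{Introduction}

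Fix a finite extension $K$ of $\Q_p$, with residue field $\F_q$, and a prime
$\ell$ different from $p$. Hansen and Zavyalov conjectured that the
weight-monodromy property of algebraic varieties over $K$ extends to smooth
proper rigid spaces with \emph{projective reduction}, that is, admitting a
formal model with projective special fiber \cite[Conjecture 1.4.7]{HZ}. For
algebraic surfaces the property is a theorem of Rapoport and Zink \cite{RZ},
combined with de Jong's alterations \cite{dJ}. For rigid spaces, semistable
alterations are only known to exist locally. We prove the conjecture for
surfaces using these local alterations alone.

We first recall the objects involved. Let $C$ be the completion of an
algebraic closure $\bar K$ of $K$. For a quasi-compact quasi-separated rigid
space $X$ over $K$, write $H^i(X)=H^i(X_C,\Ql)$. A lift of geometric Frobenius
acts on $H^i(X)$ with eigenvalues that are $q$-Weil numbers
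\cite[Theorem 1.2.5]{HZ}, and their weights lie in $[0,2i]$ by a result of Lu
and Zheng \cite[Corollary 1.3]{LZ}. We write $\gr_w$ for the graded pieces of
the resulting weight filtration and $N$ for the monodromy operator. The group
$H^i(X)$ is \emph{monodromy-pure} if
$N^j\colon \gr_{i+j}H^i(X)(j)\to \gr_{i-j}H^i(X)$ is bijective for every
$j\ge 0$.

\begin{theorem}\label{t.surf}
Let $X$ be a smooth proper rigid surface over $K$.
\begin{enumerate}
\item $H^2(X)$ is monodromy-pure.
\item If $X$ has projective reduction, then $H^i(X)$ is monodromy-pure for
    all $i$.
\item For all $i$, the complex Weil--Deligne representation obtained from
    $H^i(X)$ by Frobenius semisimplification and an embedding $\Ql\to\C$ is
    independent, up to isomorphism, of $\ell\neq p$ and of the embedding.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Part (b) is the conjecture of Hansen and Zavyalov for surfaces. The
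    hypothesis cannot be dropped, since $H^1$ of a Hopf surface is not
    monodromy-pure.
\item Part (c) is the case of surfaces and of primes $\ell\neq p$ of
    Scholze's conjecture on independence of $\ell$
    \cite[Conjecture 3.9]{Survey}. Mieda \cite{Mieda} proved the independence
    of the alternating sum of traces, which we use.
\item If $X$ has a strictly semistable formal model, the weight spectral
    sequence turns (a) into a statement about a proper log surface. That
    statement was treated by Nakkajima \cite{Nakk}, following \cite{RZ}.
\end{enumerate}
\end{remark}

Petrov and Zavyalov proved that $R\Gamma(X_C,\Ql)$ is a formal
$E_\infty$-algebra whenever $X$ is smooth and proper and all $H^i(X)$ are
monodromy-pure \cite[Theorem 1.2]{PZ}. They constructed non-formal surfaces,
and asked whether projective reduction implies formality
\cite[Theorem 1.3, Question 1.5]{PZ}. Theorem \ref{t.surf}(b) answers this for
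surfaces and $\ell\neq p$.

\begin{cor}
If $X$ is a smooth proper rigid surface over $K$ with projective reduction,
then the $E_\infty$-algebra $R\Gamma(X_C,\Ql)$ is formal.
\end{cor}

Theorem \ref{t.surf}(a) is the case $d=2$ of the following result, in which
nothing is assumed about the reduction.

\begin{theorem}\label{t.outer}
Let $X$ be a smooth proper rigid space of pure dimension $d\ge 1$ over $K$.
For $r=0$ and $r=1$, the map
\[N^{d-r}\colon \gr_{2d-r}H^d(X)(d-r)\to \gr_rH^d(X)\]
is an isomorphism.
\end{theorem}

For algebraic varieties this can be read from the weight spectral sequence of
a semistable alteration; compare the bounds of Yamamura \cite{Yama} on the
weights of inertia invariants. For rigid spaces, Hansen and Zavyalov proved
that the nearby cycles of suitable formal models are monodromy-pure
\cite[Section 1.4]{HZ}. That alone does not give Theorem \ref{t.outer},
because cohomology need not inherit purity from a monodromy-pure perverse
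sheaf, even on a projective curve \cite[Theorem 1.9]{LZ}. As in \cite{RZ},
the additional input is positivity. It takes the following form.

\begin{theorem}\label{t.pol}
In the situation of Theorem \ref{t.outer}, equip $\gr_{2d-r}H^d(X)(d-r)$ with
the bilinear form $\langle x,N^{d-r}y\rangle$, where $\langle-,-\rangle$ is
the Poincar\'e pairing. Up to a nonzero scalar and a Tate twist, this bilinear
space is
\begin{enumerate}
\item for $r=0$, the scalar extension to $\Ql$ of a positive definite
    quadratic space over $\Q$;
\item for $r=1$, the rational Tate module of a polarized abelian variety over
    $\overline{\F}_q$, with its Weil pairing.
\end{enumerate}
\end{theorem}

The proof separates rationality from positivity. By the weight bound of Lu and
Zheng, the functor $\gr_{2d-r}H^d$ is a sheaf for the \'etale topology. In
Section \ref{s.2} we use this to descend rational structures from semistable
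\'etale covers. In Section \ref{s.3} we split the bilinear form along the
supports of one graded piece of the nearby cycles. Each summand can then be
computed on a single algebraizable chart, which proves Theorems \ref{t.pol}
and \ref{t.outer}. Section \ref{s.4} treats $H^1$ in any dimension and
completes the proof of Theorem \ref{t.surf}.

We do not prove the conjecture of Hansen and Zavyalov in dimension $d\ge 3$,
where it contains the open case of Deligne's conjecture for projective
varieties. For a smooth proper threefold, Theorem \ref{t.outer} reduces the
purity of $H^3$ to the bijectivity of $N\colon\gr_4H^3(1)\to\gr_2H^3$. The
case $\ell=p$ is not considered.

\subsection*{Conventions}
Rigid spaces are quasi-compact and quasi-separated, and a \emph{cover} is a
surjective \'etale morphism. We put $k=\overline{\F}_q$. Weights on the
cohomology of a $k$-variety are defined using any model over a finite field.
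Direct images and nearby cycles are derived, and $D$ is Verdier duality.

\section{Rational structures in high weights}\label{s.2}

Fix $r\in\{0,1\}$. Let $\cA_0$ be the category of finite-dimensional
$\Q$-vector spaces, with the functor $\omega(A)=A\otimes\Ql$. Let $\cA_1$ be
the category of abelian varieties over $k$ up to isogeny, with the functor
$\omega(A)=V_\ell A(-1)$. Both categories are semisimple, and $\omega$ is exact
and faithful.

\begin{defn}
A \emph{rational structure} on a $\Ql$-vector space $E$ is an object $A$ of
$\cA_r$ with an isomorphism $\omega(A)\simeq E$. A linear map between spaces
with rational structures is \emph{rational} if it comes from $\cA_r$. A
\emph{polarization} of $E$ is a bilinear form that comes from a positive
definite form on $A$ if $r=0$, and from a positive rational multiple of a
polarization of $A$ if $r=1$.
\end{defn}

Polarizations are nondegenerate, and they pull back to polarizations along
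injective rational maps. The kernel of a rational map inherits a rational
structure. An injective rational map has a rational left inverse. Hence a
linear map is rational as soon as its composite with some injective rational
map is rational.

If $S$ is a smooth projective $k$-variety, then $H^r(S)$ has a standard
rational structure, given by $\Q^{\pi_0(S)}$ or by the Picard variety. If $S$
has pure dimension $r$, the cup product pairing is a polarization, up to a
universal sign.

For a smooth $k$-variety $V$ of pure dimension $e$, and for a smooth rigid
space $U$ of pure dimension $d$, we put
\[T_r(V)=\gr_{2e-r}H^e(V)(e-r),\qquad F_r(U)=\gr_{2d-r}H^d(U)(d-r).\]

\begin{lemma}\label{l.var}
The spaces $T_r(V)$ carry rational structures with the following properties.
\begin{enumerate}
\item For $V$ projective of dimension $r$, the structure is the standard one.
\item Pullback along a morphism between smooth varieties of the same pure
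    dimension is rational. For a dense open immersion it is injective.
\item For a smooth divisor $V_1\subseteq V$, the residue map
    $T_r(V\setminus V_1)\to T_r(V_1)$ is rational.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Voevodsky's category $\DM=\DM^{\mathrm{eff}}_{\mathrm{gm}}(k,\Q)$ and
its $\ell$-adic realization, which commutes with the six operations
\cite[Section 7.2]{CD}. The category $\DM$ has a bounded weight structure
whose heart consists of effective Chow motives \cite{Bon2}. For $M\in \DM$,
the associated weight spectral sequence is functorial from $E_2$ on
\cite[Section 2.4]{Bon1}, and it degenerates at $E_2$ for reasons of weight.
Thus $\gr_rH^i(M)$ is a cohomology group of the complex obtained by applying
$H^r$ to a complex of effective Chow motives. On effective Chow motives, $H^r$
factors through $\cA_r$. So $\gr_rH^i(M)$ has a rational structure, functorial
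in $M$.

Take for $M$ the motive with compact support $M^c(V)$. By Poincar\'e duality,
$T_r(V)=(\gr_rH^e_c(V))^\vee(-r)$, and we give it the dual rational structure.
Then (a) holds. The map in (c) is dual to a boundary map of the localization
triangle for $M^c$, hence rational. Since $M(V)^\vee\simeq M^c(V)(-e)[-2e]$, a
morphism $V'\to V$ as in (b) induces a morphism $M^c(V)\to M^c(V')$, which lies
in $\DM$ by the cancellation theorem \cite{Voe}. This proves the first
assertion of (b).

If $Z\subseteq V$ is closed of dimension $\le e-1$, then $H^e_c(Z)$ has
weights $\ge 2$ \cite[3.3.8]{WeilII}. Hence $H^e_Z(V)=H^e_c(Z)^\vee(-e)$ has
weights $\le 2e-2$, which gives the second assertion.
\end{proof}

By a \emph{semistable space} of dimension $d$ we mean the generic fiber $U$,
viewed over $K$, of a given finite disjoint union $\cU$ of quasi-compact
strictly semistable formal schemes of pure relative dimension $d$, each over
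the ring of integers of a finite extension of $K$. Hartl \cite{Hartl} proved
that every smooth rigid space of pure dimension $d$ has a cover by a
semistable space.

Let $U$ be semistable. The space $U_C$ is a disjoint union of base changes
along embeddings of fields into $C$. Let $Y$ be the disjoint union of the
corresponding geometric special fibers, and let $\Psi$ be the complex of
nearby cycles of $\Ql$ on $Y$, so that $H^*(U)=H^*(Y,\Psi)$. Number the
irreducible components $Y_i$ of $Y$. For a nonempty set $I$ of indices, put
$Y_I=\bigcap_{i\in I}Y_i$, and let $Y_I^\circ$ be the complement in $Y_I$ of
the other components.

Suppose $|I|=m+1$, and let $x_0,\dots,x_m$ be local equations in $\cU$ of the
components in $I$. The local computation of nearby cycles
\cite[Section 3]{Ill}, which applies to formal schemes by
\cite[Theorem A.4.4]{HZ}, says that $\Psi|_{Y_I^\circ}$ is locally a direct
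sum of shifted constant sheaves, with basis the cup products of distinct
Kummer classes among $[x_1],\dots,[x_m]$. In particular $\cH^t\Psi$ is
constant on $Y_I^\circ$, it vanishes there for $t>m$, and for $t=m$ it is
$\Ql(-m)$. Comparing bases on stalks shows that $\Psi|_{Y_I}$ is the direct
image of $\Psi|_{Y_I^\circ}$.

\begin{lemma}\label{l.ss}
For each $I$, the projection to the top cohomology sheaf of
$\Psi|_{Y_I^\circ}$ induces a map $\rho_I\colon F_r(U)\to T_r(Y_I^\circ)$. The
maps $\rho_{\{i\}}$ identify $F_r(U)$ with the kernel of a rational map
\[\bigoplus_i T_r(Y_i^\circ)\to\bigoplus_{|I|=2}T_r(Y_I^\circ).\]
For the resulting rational structure on $F_r(U)$, every $\rho_I$ is rational.
\end{lemma}

\begin{proof}
The closed cover of $Y$ by its components gives a spectral sequence
\begin{equation}\label{e.MV}
E_1^{a,b}=\bigoplus_{|I|=a+1}H^b(Y_I^\circ,\Psi)\Rightarrow H^{a+b}(U).
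\end{equation}
Put $e=d-m=\dim Y_I^\circ$. The group $H^s(Y_I^\circ,\cH^t\Psi)$ has weights
$\le 2\min(s,e)+2t$. This has two consequences. First, $E_1^{a,b}$ has weights
$\le 2b$, so $F_r(U)$ is the kernel of $d_1^{0,d}$ in weight $2d-r$. Second,
the groups with $t<m$ have weights $\le 2d-2$, so
\[\gr_{2d-r}H^d(Y_I^\circ,\Psi)(d-r)\simto T_r(Y_I^\circ).\]

Let $I=J\cup\{j\}$ with $J\neq\emptyset$ and $j\notin J$. Under these
isomorphisms, the restriction
$H^d(Y_J^\circ,\Psi)=H^d(Y_J,\Psi)\to H^d(Y_I^\circ,\Psi)$ induces, up to
sign, the residue map $T_r(Y_J^\circ)\to T_r(Y_I^\circ)$. Indeed, by Lemma
\ref{l.var}(b) this can be checked on a small open subset, where both maps
extract the coefficient of $[x_j]$. Thus $d_1^{0,d}$ is rational in weight
$2d-r$, and $\rho_I$ is an iterated residue of $\rho_{\{i\}}$, up to sign, for
any $i\in I$.
\end{proof}

\begin{lemma}\label{l.funct}
For any morphism $g\colon U'\to U$ of rigid spaces over $K$ between semistable
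spaces of dimension $d$, the map $g^*\colon F_r(U)\to F_r(U')$ is rational.
\end{lemma}

\begin{proof}
By Lemmas \ref{l.ss} and \ref{l.var}(b), it suffices to show that the
composite of $g^*$ with $F_r(U')\to T_r(Y')$ is rational, where $Y'$ is an
arbitrarily small nonempty open subset of a component of the special fiber of
$U'$. The map $g$ extends to formal models after an admissible blowup of
$\cU'$. As $\cU'$ is regular, this blowup is an isomorphism over a dense open
subset of the special fiber. After shrinking, we may therefore assume that
$\cU'$ is smooth and that $g$ extends to $\cU'\to\cU$. We may also assume that
$Y'$ maps into an open subset $S$ of some $Y_I^\circ$ near which the equations
$x_0,\dots,x_m$ are defined.

Each $g^*x_i$ divides a uniformizer, so it is the product of a nonzero
constant and a unit. Let $u_i\in\cO(Y')^\times$ be the reduction of this unit.
Using the bases of Kummer classes, identify $H^*(S,\Psi)$ with
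$H^*(S\times\G_m^m)$. Pullback respects cup products and sends $[x_i]$ to
$[u_i]$. Hence $H^d(U)\to H^d(Y')$ is the composite
\[H^d(U)\to H^d(S,\Psi)\simeq H^d(S\times\G_m^m)\to H^d(Y'),\]
where the last arrow is pullback along $(g,u_1,\dots,u_m)$. This arrow is
rational on $T_r$ by Lemma \ref{l.var}(b). The iterated residue
$T_r(S\times\G_m^m)\to T_r(S)$ is a rational isomorphism, and its composite
with $F_r(U)\to T_r(S\times\G_m^m)$ is $\pm\rho_I|_S$. So the first arrow is
rational as well.
\end{proof}

\begin{lemma}\label{l.desc}
Let $U'\to U$ be a cover of rigid spaces. For $w\ge 2i-1$, the sequence
\[0\to\gr_wH^i(U)\to\gr_wH^i(U')\xrightarrow{p_1^*-p_2^*}
\gr_wH^i(U'\times_UU')\]
is exact.
\end{lemma}

\begin{proof}
Let $U'_\bullet$ be the \v{C}ech nerve, and consider the spectral sequence
$E_1^{a,b}=H^b(U'_a)\Rightarrow H^{a+b}(U)$. By \cite[Corollary 1.3]{LZ}, the
terms with $b<i$ have weights $\le 2i-2$. Hence
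$\gr_wH^i(U)=\gr_wE_2^{0,i}$.
\end{proof}

\begin{prop}\label{p.rat}
Let $X$ be a smooth rigid space of pure dimension $d$ over $K$. There is a
rational structure on $F_r(X)$ such that $F_r(X)\to F_r(U)$ is rational for
every morphism $U\to X$ from a semistable space of dimension $d$.
\end{prop}

\begin{proof}
Choose semistable covers $U_0\to X$ and $U_1\to U_0\times_XU_0$. By Lemma
\ref{l.desc}, $F_r(X)$ is the kernel of the difference of the two pullbacks
$F_r(U_0)\to F_r(U_1)$. These are rational by Lemma \ref{l.funct}, so $F_r(X)$
inherits a rational structure. Given $U\to X$, choose a semistable cover
$U'\to U\times_XU_0$. The map $F_r(U)\to F_r(U')$ is injective and rational.
Its composite with $F_r(X)\to F_r(U)$ factors through $F_r(U_0)$, hence is
rational.
\end{proof}

\begin{remark}\label{r.indep}
The objects and morphisms of $\cA_r$ constructed above do not depend on
$\ell$. Let $\sigma$ be an element of the Weil group $W_K$ lying over a
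positive power of geometric Frobenius. It acts on the cohomology of the smooth
locus of the geometric special fiber of $U_0$ as pullback by a finite
$k$-endomorphism. By Lemma \ref{l.var}(b), its action on $F_r(X)$ is, up to a
power of $q$, the realization of an endomorphism in $\cA_r$ that does not
depend on $\ell$. The characteristic polynomial of $\sigma$ on $F_r(X)$
therefore has rational coefficients and is independent of $\ell$.
\end{remark}

\section{Positivity and nearby cycles}\label{s.3}

In this section $X$ is smooth and proper of pure dimension $d\ge1$, and
$r\in\{0,1\}$. We may replace $K$ by a finite extension, which only rescales
$N$. We fix a lift of Frobenius and work with sheaves on geometric special
fibers, equipped with its action. Tate twists are omitted from the notation.

Let $\cX$ be an admissible formal model of $X$. Its geometric special fiber
$Y$ is proper. The complex $P=\Psi_{\cX}\Ql[d]$ is perverse
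\cite[Theorem 4.11]{BH}. It is mixed, and it has a weight filtration
$W_\bullet$ and a monodromy operator $N$ \cite[Sections 1.1, 1.2]{HZ}. Nearby
cycles commute with duality \cite[Theorem 4.4]{GW}, so cup product and trace
give an isomorphism $\theta\colon P\simto DP$. It induces the Poincar\'e
pairing on $H^0(Y,P)=H^d(X)$. Put
\[W=W_{2d-r}P,\qquad Q=\gr^W_{2d-r}P.\]
Consider the morphism $W\to DW$ obtained from $\theta N^{d-r}$. With the twist
restored, its source has weights $\le 2d-r$ and its target has weights
$\ge 2d-r$. It is therefore induced by a morphism $\nu\colon Q\to DQ$.

The same construction applies to a strictly semistable scheme $V$ of pure
relative dimension $d$ over $\cO_K$. In that case we write $Y'$, $P'$,
$\theta'$, $W'$, $Q'$, $\nu'$. An \emph{$r$-stratum} of $V$ is a connected
component $S$ of some $Y'_I$ with $|I|=d-r+1$. It is smooth of dimension $r$.
We put $S^\circ=S\cap Y'^\circ_I$.

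\begin{lemma}\label{l.local}
The sheaf $P'$ has weights $\le 2d$, and there is an isomorphism
$Q'\simeq\bigoplus_S\Q_{\ell,S}[r]$, with $S$ running through the $r$-strata,
that has the following properties.
\begin{enumerate}
\item On $S^\circ$, the map $W'\to Q'$ is the projection to the top cohomology
    sheaf used to define $\rho_I$.
\item $\nu'$ is $c$ times the sum of the canonical self-dualities of the
    $\Q_{\ell,S}[r]$, where $c\in\Ql^\times$ depends only on $K$, $d$, and
    $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{RZ} and \cite[Section 2]{Saito}, we have
\[\gr^W_{d+j}P'\simeq\bigoplus_{\substack{s,t\ge0\\ s-t=j}}\
\bigoplus_{|I|=s+t+1}\Q_{\ell,Y'_I}(-s)[d-s-t],\]
and $N^j\colon\gr^W_{d+j}P'\to\gr^W_{d-j}P'$ is an isomorphism for $j\ge 0$.
Only sets with $|I|\le d+1$ contribute. So there are no weights above $2d$,
and for $j=d-r$ only $t=0$ occurs.

Near $S^\circ$ we have $W'=P'$. The graded pieces other than $Q'$ have no
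cohomology sheaves in degrees $>-r$ there. Hence $\cH^{-r}P'\to\cH^{-r}Q'$ is a
surjection of sheaves of rank one on $S^\circ$. We normalize the isomorphism
on the summand $S$ so that $[x_1]\cup\dots\cup[x_{d-r}]$ maps to $1$. This
gives (a).

The summands have distinct strict supports, so $\nu'$ acts on each of them as
a multiple $c_S$ of the canonical duality. Since $\nu'$ is an isomorphism,
$c_S\neq0$. The scalar $c_S$ is determined \'etale locally at a point of
$S^\circ$. There $V$ is isomorphic to the scheme
$x_0\cdots x_{d-r}=\pi$ in $\mathbb{A}^{d+1}_{\cO_K}$, for a fixed uniformizer
$\pi$. Reordering the coordinates changes the generator by a sign, which does
not affect $c_S$. This gives (b).
\end{proof}

Following \cite{HZ}, we compare $P$ with this case on algebraizable charts.
Cover $\cX$ by finitely many affine opens $\cU$. Each is the completion of a
flat affine $\cO_K$-scheme $U$ of finite type with smooth generic fiber
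\cite[Th\'eor\`eme 7]{Elkik}. On the special fiber $Y_U\subseteq Y$ of $U$,
the complex $P$ is the complex of algebraic nearby cycles
\cite[Theorem A.4.4]{HZ}. This identification respects $\theta$. Indeed, by
duality the analytic and algebraic trace maps differ by a locally constant
function on the generic fiber, and both send the class of a point to $1$.

By \cite[Theorem 6.5]{dJ} and \cite[Lemma 1.11]{Saito}, after a finite
extension of $K$ we can find, for every chart, a proper surjective generically
finite morphism $V\to U$ with $V$ strictly semistable over $\cO_K$. Let $e$ be
the locally constant function on $V$ whose value on a connected component is
the total degree of $V$ over the irreducible component of $U$ that it
dominates. Let $f\colon Y'\to Y_U$ be the induced map of geometric special
fibers. Pullback gives a morphism $u\colon P|_{Y_U}\to f_*P'$ commuting with
$N$.

On generic fibers, pullback followed by its dual is multiplication by the
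degree. Nearby cycles commute with proper direct images and with duality
\cite[Section 4]{Ill}. Thus on $Y_U$ we have
\begin{equation}\label{e.theta}
\theta=D(u)\circ f_*(e^{-1}\theta')\circ u.
\end{equation}
In particular $u$ has a left inverse. Since $f$ is proper, it follows that $P$
has weights $\le 2d$.

\begin{lemma}\label{l.chart}
On $Y_U$, the map $u$ lifts uniquely to $\phi\colon W\to f_*W'$. Let
$\psi\colon W\to f_*Q'$ be the induced map. Then $\pH^0(\psi)$ induces an
injection $j\colon Q|_{Y_U}\to\pH^0f_*Q'$, and
\begin{equation}\label{e.nu}
\nu|_{Y_U}=D(j)\circ\pH^0f_*(e^{-1}\nu')\circ j.
\end{equation}
In particular, the support of $Q$ has dimension $\le r$.
\end{lemma}

\begin{proof}
For $r=0$ we have $W'=P'$. For $r=1$, the complex $f_*(P'/W')$ is a punctual
perverse sheaf of weight $2d$. The map from $W$ to it vanishes by weights, and
there are no nonzero maps from $W$ to its shift by $[-1]$. So $\phi$ exists
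and is unique.

The target of $\pH^0(\psi)$ is pure of weight $2d-r$, so $\pH^0(\psi)$ factors
through $Q$. Let $R\subseteq W$ be its kernel. The map $\pH^0(\phi)$ is
injective because $u$ has a left inverse. It sends $R$ into the image of
$\pH^0f_*W_{2d-r-1}P'$, which has weights $<2d-r$. Hence $R=W_{2d-r-1}P$, and
$j$ is injective.

Compose \eqref{e.theta} with $N^{d-r}$ and restrict to $W$. The resulting map
$W\to DW$ equals $D(\psi)\circ f_*(e^{-1}\nu')\circ\psi$. Applying $\pH^0$
gives \eqref{e.nu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.pol}]
The pure perverse sheaf $Q$ is geometrically semisimple
\cite[Th\'eor\`eme 5.3.8]{BBD}. Write $Q=\bigoplus_ZQ_Z$, where $Q_Z$ has
strict support $Z$. The $Z$ are points or irreducible proper curves. The map
$\nu$ respects this decomposition.

For each $Z$, choose one chart $V\to U$ such that $Y_U$ contains the generic
point of $Z$. Let $\cS_Z$ be the set of $r$-strata $S$ of $V$ for which $f(S)$
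is dense in $Z$. For $S\in\cS_Z$, let $e_S$ be the value of $e$ on $S$, let
$\bar S$ be the smooth compactification of $S$, and let
$\bar f\colon\bar S\to Z$ extend $f$. If $Z$ is a point, then $S=\bar S$,
since $f$ is proper. If $Z$ is a curve, then $\bar f$ is finite. In both
cases
\[R_S=\pH^0\bar f_*\Q_{\ell,\bar S}[r]\]
is a semisimple perverse sheaf, which is zero or has strict support $Z$, and
$H^0(Y,R_S)=H^r(\bar S)$.

The part of $\pH^0f_*Q'$ with strict support $Z\cap Y_U$ is the restriction of
$\bigoplus_{S\in\cS_Z}R_S$. By intermediate extension, $j$ gives a split
injection
\[Q_Z\to\bigoplus_{S\in\cS_Z}R_S.\]
A morphism between perverse sheaves with strict support $Z$ is determined on a
dense open subset of $Z$. So \eqref{e.nu} and Lemma \ref{l.local}(b) show that
the form defined by $\nu$ on $H^0(Y,Q_Z)$ is the restriction of the form
$c\sum_{S\in\cS_Z}e_S^{-1}\int_{\bar S}x_S\cup y_S$ on
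$\bigoplus_{S\in\cS_Z}H^r(\bar S)$, up to a universal sign that we absorb into
$c$.

Identify $F_r(X)$ with the sum of the generalized Frobenius eigenspaces of
weight $2d-r$ in $H^0(Y,P)$. If $r=0$, then $P=W$. If $r=1$, then $P/W$ is
punctual of weight $2d$, by the case $r=0$ of Lemma \ref{l.chart}. In both
cases $F_r(X)$ is also the part of weight $2d-r$ of $H^0(Y,W)$. It injects
into $H^0(Y,Q)$, because $Y$ is proper and hence $H^0(Y,W_{2d-r-1}P)$ has
weights $<2d-r$. We obtain an injection
\[\lambda=(\lambda_S)\colon F_r(X)\to
\bigoplus_Z\bigoplus_{S\in\cS_Z}H^r(\bar S)\]
such that
\begin{equation}\label{e.form}
\langle x,N^{d-r}y\rangle
=c\sum_Z\sum_{S\in\cS_Z}e_S^{-1}\int_{\bar S}\lambda_S(x)\cup\lambda_S(y).
\end{equation}

It remains to prove that each $\lambda_S$ is rational for the structure of
Proposition \ref{p.rat}. Let $\psi_S\colon W\to f_*\Q_{\ell,S}[r]$ be the
component of $\psi$ at $S$. We claim that
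$\lambda_S(x)|_S=\psi_S(x)$ in $H^r(S)$. If $f|_S$ is finite, the target of
$\psi_S$ is perverse and $\psi_S=\pH^0(\psi_S)$, so the claim holds by
construction. Otherwise $S$ is a proper curve contracted by $f$. Then $\psi_S$
factors through the perverse truncation in degrees $\le0$ of its target. The
map from this truncation to $R_S$ is the identity of $H^1(S)$ on $H^0(Y_U,-)$,
and the claim follows.

Let $\hat V_\eta$ be the generic fiber of the formal completion of $V$. It is
a semistable space mapping to $X$. By the claim and Lemma \ref{l.local}(a),
the composite of $\lambda_S$ with the injective rational map
$H^r(\bar S)\to T_r(S^\circ)$ is
\[F_r(X)\to F_r(\hat V_\eta)\xrightarrow{\rho_I}T_r(Y'^\circ_I)
\to T_r(S^\circ).\]
This is rational by Proposition \ref{p.rat} and Lemma \ref{l.ss}. Hence
$\lambda$ is an injective rational map. As the numbers $e_S^{-1}$ are positive
and rational, \eqref{e.form} is a nonzero multiple of a polarization of
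$F_r(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.outer}]
By Theorem \ref{t.pol}, the form $\langle x,N^{d-r}y\rangle$ is nondegenerate,
so $N^{d-r}$ is injective on $\gr_{2d-r}H^d(X)$. By Poincar\'e duality,
$\gr_rH^d(X)$ has the same dimension.
\end{proof}

\section{First cohomology and surfaces}\label{s.4}

Call a semistable space \emph{small} if its model is affine and, in each
connected component of its geometric special fiber, every intersection of
irreducible components is nonempty and connected. Any closed point of the
special fiber of a semistable model becomes rational after an unramified
extension, and it then has an affine neighborhood with this property. So every
smooth rigid space of pure dimension has a cover by a small semistable space.

For a rigid space $U$, consider the group of units defined on $U_L$ for some
finite extension $L\subseteq\bar K$ of $K$. Call a unit \emph{trivial} if it
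has the form $ah$, with $a$ locally constant and $h-1$ topologically
nilpotent. Let $\Lambda(U)$ be the quotient by the trivial units, tensored
with $\Q$. It is a representation of $G_K=\mathrm{Gal}(\bar K/K)$, functorial
in $U$.

\begin{lemma}\label{l.units}
Let $U$ be a small semistable space. Then $H^1(U)$ has weights in $\{1,2\}$,
and Kummer classes give an isomorphism
$\Lambda(U)\otimes\Ql\simto\gr_2H^1(U)(1)$.
\end{lemma}

\begin{proof}
We may assume that $U$ is geometrically connected and that its model $\cU$ is
strictly semistable over $\cO_K$. The row $b=0$ of \eqref{e.MV} is the cochain
complex of a simplex. Hence $H^1(U)$ injects into
$\bigoplus_iH^1(Y_i^\circ)$, which proves the assertion on weights.

A unit $f$, rescaled by a constant for each $i$, has reductions
$f_i\in\cO(Y_i^\circ)^\times/k^\times$. Suppose that all $f_i$ are constant,
and rescale $f$ to have supremum norm $1$. Its reduction is then a nonzero
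function on $Y$ that is constant on every component. Since $Y$ is connected,
$f$ is trivial. Thus $\Lambda(U)$ injects into
$\bigoplus_i(\cO(Y_i^\circ)^\times/k^\times)\otimes\Q$. After tensoring with
$\Ql$, the latter injects into $\bigoplus_i\gr_2H^1(Y_i^\circ)(1)$. This proves
injectivity.

Inertia acts trivially on $H^1(Y_i^\circ)$. Frobenius acts with finite order
on $\gr_2H^1(Y_i^\circ)(1)$, as one sees by taking residues on a normal
crossings compactification of an alteration. After an unramified extension, we
may therefore assume that $\gr_2H^1(U)(1)=H^1(U)(1)^{G_K}$ and that $U$ has a
$K$-point. Every class in this space then lifts to the arithmetic cohomology
group $H^1_{\text{\'et}}(U,\Ql(1))$.

Since $\cU$ is affine and regular, $\Pic(U)$ is a quotient of
$\Pic(\cU)=\Pic(\cU_s)$. This group is finitely generated, by Mayer--Vietoris
and the finite generation of units and Picard groups of smooth varieties over
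a finite field. So $T_\ell\Pic(U)=0$. By the Kummer sequence,
$H^1_{\text{\'et}}(U,\Z_\ell(1))$ is the $\ell$-adic completion of
$\cO(U)^\times$. This proves surjectivity.
\end{proof}

\begin{prop}\label{p.H1}
Let $X$ be a smooth proper rigid space of pure dimension over $K$.
\begin{enumerate}
\item The representation $\gr_2H^1(X)(1)$ is the scalar extension of a
    representation of $G_K$ over $\Q$ that is independent of $\ell$.
\item The map $N\colon\gr_2H^1(X)(1)\to\gr_0H^1(X)$ is injective.
\item If $X$ has projective reduction, then $H^1(X)$ is monodromy-pure.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Choose small semistable covers $U_0\to X$ and $U_1\to U_0\times_XU_0$. Let
$\Lambda$ be the equalizer of the two maps $\Lambda(U_0)\to\Lambda(U_1)$. By
Lemmas \ref{l.desc} and \ref{l.units}, $\gr_2H^1(X)(1)=\Lambda\otimes\Ql$.

(b) We enlarge $K$ whenever convenient, and assume that $X$ is geometrically
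connected. Let $\check H^1(-)$ denote the first cohomology of the simplicial
set of geometric connected components of the \v{C}ech nerve of $U_0\to X$. The
kernel of $H^1(X)\to H^1(U_0)$ is $\check H^1(\Ql)$, and $H^1(U_0)$ has
positive weights. Hence $\gr_0H^1(X)=\check H^1(\Q)\otimes\Ql$.

Take an element of $\Lambda$. A multiple of it is represented by a unit $f$ on
$U_0$ such that $p_1^*f/p_2^*f$ becomes trivial on $U_1$. After replacing $f$
by a power, we have
\[p_1^*f/p_2^*f=\pi^\alpha h\]
on $U_0\times_XU_0$, where $\pi$ is a uniformizer, $\alpha$ is a locally
constant integer-valued function, and $h-1$ is topologically nilpotent. Both
$\alpha$ and $h$ are cocycles.

Choose compatible $\ell^n$-th roots of $\pi$, and take the $\ell^n$-th roots
of $h$ that are congruent to $1$. These glue the Kummer torsors of $f$ to a
class $x_f\in H^1(X)(1)$. An element $\sigma$ of inertia multiplies the chosen
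roots of $\pi$ by the tame character $t_\ell(\sigma)$. Thus
$Nx_f=\pm[\alpha]$, with a universal sign. It follows that $N$ is the scalar
extension of a $\Q$-linear map $\Lambda\to\check H^1(\Q)$, and it suffices to
show that this map is injective.

Suppose $[\alpha]=0$. After raising $f$ to a power and multiplying it by a
locally constant function, we may assume that $\alpha=0$ and that $f$ has
supremum norm $1$. Then $f$ defines a global section of the \'etale sheaf
$\cO^+/\varpi$ on $X_C$, for some $\varpi\in\cO_C$ with $|p|\le|\varpi|<1$.
Multiplication by $p/\varpi$ embeds this sheaf into $\cO^+/p$. Since $X_C$ is
proper and connected, $H^0(X_C,\cO^+/p)$ is almost isomorphic to $\cO_C/p$
\cite[Theorem 5.1]{Scholze}. Hence $f$ is congruent to a constant modulo a
topologically nilpotent function. This constant has absolute value $1$, so $f$
is trivial.

(c) By (b), it remains to prove that $N$ is surjective onto $\gr_0H^1(X)$. For
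$X$ with projective reduction and a rational point, the Picard functor is
representable by Warner \cite{Warner}, and its identity component $A$ is
proper by Li \cite{Li}; see also \cite{HL}. Kummer theory embeds $V_\ell A$
into $H^1(X)(1)$.

Let $\alpha$ be an integral \v{C}ech cocycle. The transition functions
$t^\alpha$ define a line bundle on $X\times\G_m$, and hence a homomorphism
$\G_m\to A$. The induced map $\Ql(1)\to V_\ell A$ has image the line spanned
by $[\alpha]$. So $V_\ell A(-1)$ contains the weight zero part of $H^1(X)$.

By L\"utkebohmert's uniformization theorem \cite{Lut}, after a finite
extension $A$ is the quotient of a semiabelian variety by a lattice of full
rank in the valuation space of its torus. The operator $N$ on $V_\ell A$ is
given by the valuation map on this lattice. It therefore maps onto the weight
zero part of $V_\ell A(-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.surf}]
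The weights of $H^2(X)$ lie in $[0,4]$, so (a) is Theorem \ref{t.outer} for
$d=2$. Part (b) follows from (a), Proposition \ref{p.H1}(c), and Poincar\'e
duality.

For (c), call a family of virtual $\ell$-adic representations of $W_K$
\emph{compatible} if, for each $\sigma$ lying over a positive power of
geometric Frobenius, the characteristic rational function of $\sigma$ has
coefficients in $\Q$ and does not depend on $\ell$. Compatibility is preserved
by differences, duals, Tate twists, and passage to the part of a given weight.

Mieda's theorem \cite[Theorem 1.2]{Mieda} says that the alternating sum of the
traces of such a $\sigma$ on the $H^i(X)$ is an integer independent of $\ell$.
Applying it to all powers of $\sigma$, we see that $\sum_i(-1)^iH^i(X)$ is
compatible. So are $H^0(X)$ and $H^4(X)$. By Remark \ref{r.indep} and duality,
$\gr_wH^2(X)$ is compatible for $w=0,1,3,4$.

By duality, $H^3(X)$ has weights in $[2,4]$. Taking the parts of weight $0$
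and $1$ in the alternating sum thus shows that $\gr_0H^1(X)$ and $\gr_1H^1(X)$
are compatible. By Proposition \ref{p.H1}(a), $\gr_2H^1(X)$ is compatible.
Hence $H^1(X)$ and $H^3(X)$ are compatible, and finally so is $H^2(X)$.

Since Frobenius acts invertibly, a semisimple representation of $W_K$ is
determined by the traces of the elements $\sigma$ above. It remains to see
that the monodromy operator is determined up to isomorphism by the semisimple
representations $\gr_wH^i(X)$. For $i=2$ this follows from (a) and the
primitive decomposition. For $i=1$, Proposition \ref{p.H1}(b) shows that the
Frobenius semisimplification is the direct sum of a representation with $N=0$
and the tensor product of the semisimplification of $\gr_2H^1(X)$ with a
two-dimensional special representation. Both summands are determined by the
graded pieces. The case $i=3$ follows by duality, and $N=0$ for $i=0,4$.
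\end{proof}

\begin{thebibliography}{99}
\bibitem{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux
pervers}, Ast\'erisque 100 (1982).
\bibitem{BH} B.~Bhatt and D.~Hansen, \emph{The six functors for
Zariski-constructible sheaves in rigid geometry}, Compos. Math. 158 (2022).
\bibitem{Bon1} M.~Bondarko, \emph{Weight structures vs.\ t-structures; weight
filtrations, spectral sequences, and complexes}, J. K-Theory 6 (2010).
\bibitem{Bon2} M.~Bondarko, \emph{$\Z[1/p]$-motivic resolution of
singularities}, Compos. Math. 147 (2011).
\bibitem{CD} D.-C.~Cisinski and F.~D\'eglise, \emph{\'Etale motives}, Compos.
Math. 152 (2016).
\bibitem{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations},
Publ. Math. IH\'ES 83 (1996).
\bibitem{WeilII} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math.
IH\'ES 52 (1980).
\bibitem{Elkik} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans
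un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 6 (1973).
\bibitem{GW} I.~Gaisin and J.~Welliaveetil, \emph{Constructibility and
reflexivity in non-Archimedean geometry}, Int. Math. Res. Not. (2021).
\bibitem{HL} D.~Hansen and S.~Li, \emph{Line bundles on rigid varieties and
Hodge symmetry}, Math. Z. 296 (2020).
\bibitem{HZ} D.~Hansen and B.~Zavyalov, \emph{Arithmetic properties of
$\ell$-adic \'etale cohomology and nearby cycles of rigid analytic spaces},
arXiv:2301.01800.
\bibitem{Hartl} U.~Hartl, \emph{Semi-stable models for rigid-analytic spaces},
Manuscripta Math. 110 (2003).
\bibitem{Ill} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale},
Ast\'erisque 223 (1994).
\bibitem{Li} S.~Li, \emph{On rigid varieties with projective reduction}, J.
Algebraic Geom. 29 (2020).
\bibitem{LZ} Q.~Lu and W.~Zheng, \emph{Slopes and weights of $\ell$-adic
cohomology of rigid spaces}, arXiv preprint (2025).
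\bibitem{Lut} W.~L\"utkebohmert, \emph{The structure of proper rigid groups},
J. Reine Angew. Math. 468 (1995).
\bibitem{Mieda} Y.~Mieda, \emph{On $\ell$-independence for the \'etale
cohomology of rigid spaces over local fields}, Compos. Math. 143 (2007).
\bibitem{Nakk} Y.~Nakkajima, \emph{Signs in weight spectral sequences,
monodromy-weight conjectures, log Hodge symmetry and degenerations of
surfaces}, Rend. Semin. Mat. Univ. Padova 116 (2006).
\bibitem{PZ} A.~Petrov and B.~Zavyalov, \emph{Formality for rigid-analytic
spaces satisfying the weight-monodromy conjecture}, arXiv:2607.14517.
\bibitem{RZ} M.~Rapoport and Th.~Zink, \emph{\"Uber die lokale Zetafunktion
von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in
ungleicher Charakteristik}, Invent. Math. 68 (1982).
\bibitem{Saito} T.~Saito, \emph{Weight spectral sequences and independence of
$\ell$}, J. Inst. Math. Jussieu 2 (2003).
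\bibitem{Scholze} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic
varieties}, Forum Math. Pi 1 (2013).
\bibitem{Survey} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current
Developments in Mathematics 2012, Int. Press, 2013.
\bibitem{Voe} V.~Voevodsky, \emph{Cancellation theorem}, Doc. Math., Extra
Vol. Suslin (2010).
\bibitem{Warner} E.~Warner, \emph{Adic moduli spaces}, Ph.D. thesis, Stanford
University, 2017.
\bibitem{Yama} Y.~Yamamura, \emph{Weights in \'etale cohomology over
mixed-characteristic local fields and applications to anabelian geometry},
arXiv:2608.01089.
\end{thebibliography}

\end{document}
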